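# Exceptional Dehn fillings of knot manifolds at distance greater than five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gordon's conjecture that two exceptional slopes on a hyperbolic knot manifold $M$ have distance at most $5$, unless $M$ is one of four Dehn fillings of the Whitehead link exterior. The proof has two cases. When $M$ is a filling of a necklace manifold with at most seven beads, we use genus two Heegaard diagrams to reduce to known classifications. Otherwise the cusp has area greater than $5.24$ and a very short slope, and we derive incompatible upper and lower bounds on its size.

## 1. Introduction

A *hyperbolic knot manifold* is a compact, connected, orientable $3$-manifold $M$, bounded by a torus, whose interior is complete hyperbolic of finite volume. A slope $\alpha$ on $\partial M$ is *exceptional* if $M(\alpha)$ is not hyperbolic. Let $Wh$ be the Whitehead link exterior.

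**Conjecture 1.1** (Gordon [Go2, Conjecture 3.4]). *If a hyperbolic knot manifold has exceptional slopes $\alpha,\beta$ with $\Delta(\alpha,\beta)>5$, then it is $Wh(1)$, $Wh(2)$, $Wh(-5)$ or $Wh(-5/2)$.*

These manifolds have toroidal slopes at distance $8$, $6$, $8$ and $7$ respectively, and the first is the figure eight knot exterior. Distance $5$ occurs on infinitely many manifolds [BGZ3, §2].

Gordon [Go1] proved the conjecture when both fillings are toroidal. Boyer, Gordon and Zhang [BGZ1, BGZ2, BGZ3] proved it when one is toroidal and the other is Seifert fibred, apart from certain punctured torus bundles and semi-bundles. These arguments start from an embedded essential surface, which need not exist when both fillings are small Seifert manifolds.

For arbitrary exceptional slopes, Lackenby and Meyerhoff [LM] proved that $\Delta\le 8$, and Agol [Ag2] showed that there are at most finitely many counterexamples. Gabai, Haraway, Meyerhoff, Thurston and Yarmola [GHMTY] (see also [Cr]) proved the companion statement that only $Wh(1)$ has more than eight exceptional slopes.

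We prove the conjecture in full.

**Theorem 1.2.** *Let $M$ be a hyperbolic knot manifold other than $Wh(1)$, $Wh(2)$, $Wh(-5)$ and $Wh(-5/2)$. Then $\Delta(\alpha,\beta)\le5$ for all exceptional slopes $\alpha,\beta$ on $\partial M$.*

The four excluded manifolds are fillings of the magic manifold. So [MP, Corollary A.6] gives the following, which is [BGZ3, Conjecture 1.1].

**Corollary 1.3.** *If $M(\alpha)$ is Seifert fibred, $M(\beta)$ is toroidal and $\Delta(\alpha,\beta)>5$, then $M$ is the figure eight knot exterior.*

The proof uses geometrization and the results quoted in §2, several of which are computer-assisted. It needs no new computer search. Its numerical steps are one-variable inequalities and evaluations of convex functions at listed points.

Sections 2 and 3 contain reductions and background. Section 4 gives a criterion for $M$ to be a filling of the minimally twisted five-chain link; this link is used for a similar purpose in [BGZ3]. Section 5 treats necklace manifolds. The other case is set up in §6, and the two incompatible bounds are proved in §7 and §§8–9. Section 7 refines the $6$-theorem in the spirit of [LM, §4], and §8 uses the horoball triples of [GMM].

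## 2. Initial assumptions and reductions

Call $M$ a *counterexample* if it violates Theorem 1.2.

**Theorem 2.1** ([Ag1], [La]). *Choose horocusps with disjoint embedded interiors in a cusped hyperbolic $3$-manifold. Filling each cusp along a slope of length greater than $6$ gives a hyperbolic manifold.*

Following [Ma], let $M_5$ be the exterior of the minimally twisted five-chain link, $N_4$ the exterior of the alternating four-chain link, and $N_3=N_4(1)$.

**Theorem 2.2.** *$M$ is not a counterexample in either of these cases:*

1. *$M$ has an ideal triangulation with at most nine tetrahedra* [Du, §3.2];
2. *$M$ is a Dehn filling of $M_5$* ([MP, Appendix A] and [Ro, Theorems 3 and 4]).

By [Mat, Chapter 2], case (1) applies whenever $M$ has an almost simple spine with at most nine vertices.

**Theorem 2.3** ([Ma, §§1–2]). *The manifolds $N_3(-1)$, $N_3(-2)$, $N_3(-3)$ are fillings of $M_5$. The exceptional slopes on a cusp of $N_3$ are $0$ and $\infty$. Up to symmetry, exactly one non-hyperbolic filling of $N_3$ uses none of the slopes $-3,-2,-1,0,1,\infty$.*

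That filling is $N_3(2,2,2)$. To see this, join the discs bounded by the three components by two half-twisted bands at each clasp. The result has Euler characteristic $-3$ and boundary slopes $(2,2,2)$, so it caps off to a Klein bottle or a non-separating torus.

Attach a $1$-handle to $T^2\times I$ along $T^2\times1$. Let $\Sigma$ be the genus two boundary component and $D\subset\Sigma$ the belt circle. A *necklace manifold* is obtained by attaching a $2$-handle along an essential curve $E\subset\Sigma$ with $k=|D\cap E|\le7$. We call $T^2\times0$ its *inner* boundary and the other boundary tori *outer*. Fillings of necklace manifolds are taken on the outer tori.

**Theorem 2.4** ([GHMTY, §1]). *If the maximal cusp torus of $M$ has area at most $5.24$, then $M$ is a filling of a necklace manifold.*

**Assumptions 2.5.** From now on $M$ is a counterexample, and $\alpha,\beta$ are exceptional slopes with $\Delta(\alpha,\beta)\ge6$.

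## 3. Horoballs and singular surfaces

Let $N=\mathbb H^3/\Gamma$ be a cusped manifold with an invariant family of horoballs. The *$\lambda$-length* of two horoballs at signed distance $t$ is $e^{t/2}$ [Pe]. Represent the horoballs equivariantly by vectors in $\mathbb C^2/\pm1$, so that $\lambda(u,v)=|\det(u,v)|$. Put one horoball at $\infty$ with height $1$, and identify the others with their centres in $\mathbb C$. Then
$$u-v=\pm\frac{\det(u,v)}{\det(\infty,u)\det(\infty,v)}.\tag{3.1}$$
In particular an ideal triangle with $\lambda$-lengths $p,q,r$ has horocyclic *corners* of lengths $p/qr$, $q/pr$, $r/pq$.

**Lemma 3.1.** *Suppose that filling all cusps of $N$ gives a non-hyperbolic manifold. Then there is an ideally triangulated surface $S$ and a map $S\to N$, taking triangles to geodesic ideal triangles, with the following properties.*

1. *$S$ has at most $2n$ triangles, where $n\ge1$ is the number of punctures sent to non-zero multiples of filling slopes.*
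2. *The $\lambda$-lengths of each triangle are the sides of a Euclidean triangle. The two Euclidean angles opposite any edge have sum at most $\pi$.*

*Proof.* The surface is the one used to prove Theorem 2.1. Let $Y$ be the filled manifold and $V$ the union of the filling tori. By geometrization, at least one of the following singular surfaces exists:

- a disc in $(Y,V)$ whose boundary is essential in $V$;
- an essential sphere;
- an essential annulus in $(Y,V)$;
- a $\pi_1$-injective torus.

Take the first type that exists. Arrange that the preimage of $V$ consists of boundary collars and $n$ discs, with $n$ minimal, and let $S$ be the complement of this preimage. Since $N$ is hyperbolic, $-n\le\chi(S)<0$. No essential simple arc of $S$ is homotopic into a cusp, since pushing it into $V$ would reduce $n$ or produce a surface of an earlier type. So every ideal triangulation of $S$ can be straightened.

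Choose a triangulation minimizing the sum over triangles of the product of their three $\lambda$-lengths. Let an edge of $\lambda$-length $e$ have neighbours $p,q$ in one triangle and $r,s$ in another, in cyclic order, and let $f$ be the other diagonal. Minimality gives $e(pq+rs)\le f(ps+qr)$, and Ptolemy's inequality gives $ef\le pr+qs$. Hence
$$\frac{p^2+q^2-e^2}{2pq}+\frac{r^2+s^2-e^2}{2rs}\ge0 .$$
This also holds for the repeated edge of a self-folded triangle. If $e\ge p+q$, it gives $|r-s|\ge e$, so the triangle inequality also fails at a longer edge. Thus it never fails, and (2) follows. ∎

Write the angles opposite an edge as $\pi/2-\psi$ and $\pi/2-\psi'$, so that $\psi+\psi'\ge0$. The corners at each puncture form a closed *boundary polygon* on a cusp torus. If $S$ has $T$ triangles, then for every $\kappa$ the total length of these polygons is
$$\pi\kappa T+\sum_{\text{edges}}\Big(\frac2\lambda(\sin\psi+\sin\psi')-2\kappa(\psi+\psi')\Big).\tag{3.2}$$
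The summand is at most $2\Phi(1/\lambda)$, where
$$\Phi(r)=\max_{0\le\psi\le\pi/2}2(r\sin\psi-\kappa\psi).$$

## 4. Recognizing fillings of $M_5$

The quotient of $\Sigma$ by its hyperelliptic involution is a sphere with six marked points. Non-separating curves project to arcs joining marked points. Essential separating curves project to *balanced circles*, which have three marked points on each side.

Two balanced circles $S_1,S_2$ determine a manifold with four boundary tori, obtained by attaching $2$-handles to opposite sides of $\Sigma\times I$ along their lifts. Call the pair *good* if some point of $S_1\cap S_2$ can be joined to four marked points by disjoint paths, one starting in each quadrant, which otherwise miss $S_1\cup S_2$.

**Lemma 4.1.** *The manifold of a good pair is a filling of $M_5$.*

*Proof.* The manifold $M_5$ is the double cover of the boundary of a $4$-simplex, with its vertices removed, branched over the $1$-skeleton (see [Ma]). Use barycentric coordinates $x_0,\dots,x_4$.

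The sphere $x_1+x_2=x_3+x_4$ passes through vertex $0$ and meets the edges $13,14,23,24$. On it, the circles $x_1=x_2$ and $x_3=x_4$ cross at vertex $0$ and at one other point, and each of the four lunes meets one of these edges. On one side of the sphere, the first circle bounds a disc separating cone neighbourhoods of vertices $1$ and $2$. On the other side, the second circle does the same for vertices $3$ and $4$.

Replace vertex $0$ by a two-strand braid joining $01,02$ to $03,04$. The double branched cover is a filling of $M_5$. It is also the manifold of two balanced circles which cross once outside a disc $\Omega$ containing two marked points. Each circle meets $\Omega$ in an arc separating those two points. Varying the braid changes one arc by arbitrary half twists, so every such pair of arcs occurs.

A good pair has this form: take $\Omega$ to be the complement of a thin neighbourhood of the four paths. ∎

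In a diagram of arcs and circles, call a marked point *free* if it is not an endpoint of an arc. The diagram is *full* if each complementary region contains at most one free point.

**Lemma 4.2.** *Suppose that a balanced circle $S$ and an arc $e$ cross at most four times and form a full diagram. Then some balanced circle disjoint from $e$ forms a good pair with $S$.*

*Proof.* There are four free points, so there are three or four crossings. Follow $e$ from an endpoint $p$, and call the side of $S$ containing $p$ the near side. Every far region contains a free point, and at most one near region does not.

The second segment of $e$ cuts off a far bigon $f$. Let $S'$ bound a neighbourhood of $e\cup f$, and consider the two crossings of $S$ and $S'$ next to the corners of $f$. At each of them, three quadrants lead respectively to $p$, to the free point of $f$, and to the free point in the far region adjoining $f$. The two remaining quadrants lie in near regions separated by the third segment of $e$. One of these regions contains a free point. ∎

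## 5. The proof of Theorem 1.2 when $M$ is a filling of a necklace manifold

**Proposition 5.1.** *A counterexample is not a filling of a necklace manifold.*

Suppose that $M$ is a filling of a necklace manifold $W$. Put $D$ and $E$ in minimal position, and let $d,e$ be their images in the sphere. By Lemma 4.1 and Theorem 2.2, there is no good pair with $S_1\cap d=S_2\cap e=\emptyset$.

### 5.1. Reduction to four diagrams

Suppose first that $d\cup e$ is not full. An arc joining two free points in one region lifts to a curve $c$ disjoint from $D\cup E$. This curve is essential on $\partial M$ and on an outer torus. It is not a proper power in $\pi_1(M)$, so it is a longitude of the corresponding filling torus.

If $E$ is non-separating, then $\Sigma-N(c)$, together with the discs bounded by $D$ and $E$, is a spine of $M$ with $k\le7$ vertices. This contradicts Theorem 2.2.

If $E$ separates, then $D$ meets the punctured torus containing $c$ in at most three arcs, all parallel to $c$. Twisting along the annulus from $c$ to $\partial M$, we may take the meridian on that side to meet $D$ at most three times. We use that meridian in place of $E$.

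We may therefore assume that the diagram is full. Then $E$ is non-separating, by Lemma 4.2.

Let $d$ and $e$ have $c$ interior crossings and $s$ common endpoints, so $k=2c+s$. There are $c+s$ regions and $2+s$ free points. So either $c=2$ and no region is empty, or $c=3$ and exactly one region is empty. The empty region is not a bigon.

Let $J$ be a bigon region, or an end segment of $e$ whose endpoint is not on $d$. Then $S_1=\partial N(d\cup J)$ is balanced, and it meets $e$ in $k-2$ or $k-1$ points respectively. Take $J$ to be an end segment if $k\le5$, and a bigon if $k=6$ and one exists. In these cases the free points inside $S_1$ lie in different regions, so Lemma 4.2 applies.

For the other cases, number the crossings $1,2,3$ along $d$, starting from the common endpoint $0$ if there is one. Write $i^\pm$ for the two sides of $d$ at crossing $i$, and list the segments of $e$ having both ends on $d$. Up to symmetry, the only diagram with $k=6$ and no bigon is (0) below. Following $e$ from $0$ shows that the diagrams with $k=7$ are (1)–(9).

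| | segments | | segments |
|---|---|---|---|
| (0) | $1^-2^+,\ 2^-3^+$ | (5) | $01^+,\ 1^-2^-,\ 2^+3^+$ |
| (1) | $01^+,\ 1^-2^+,\ 2^-3^+$ | (6) | $01^+,\ 1^-2^-,\ 2^+3^-$ |
| (2) | $01^+,\ 1^-2^+,\ 2^-3^-$ | (7) | $02^+,\ 2^-3^-,\ 3^+1^-$ |
| (3) | $01^+,\ 1^-3^+,\ 3^-2^-$ | (8) | $03^+,\ 3^-2^-,\ 2^+1^+$ |
| (4) | $01^+,\ 1^-3^-,\ 3^+2^+$ | (9) | $03^+,\ 3^-1^-,\ 1^+2^+$ |

Suppose that the empty region is a quadrilateral, where an end segment counts as two sides. Set aside the region between $1^-2^+$ and $2^-3^+$ in (0) and (1). In every other case, after possibly exchanging $d$ and $e$, the empty region contains an end segment $J$ of $e$ or, failing that, shares a side along $e$ with a bigon $J$. It then becomes an empty bigon of $S_1\cup e$, and removing this leaves at most four crossings. The new diagram is full: either there is only one free point inside $S_1$, or there are two and one of them is alone in a bigon. So Lemma 4.2 applies.

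Suppose next that the empty region has more than four sides. This happens only in (2)–(6) and (8). In (2)–(5) there is a bigon $f$ with corners $0,1$ and a bigon $f'$ with corners $2,3$. Put $S_1=\partial N(d\cup f)$ and $S_2=\partial N(e\cup f')$, with $S_1$ outermost along $01^+$ and $S_2$ outermost along $d\cap f'$.

The circles cross once on each side of $e$ near $1^-$. At both crossings, three quadrants lead to $0$, to the free point of $f$, and to the other endpoint of $e$. The two remaining quadrants lie in different regions of $d\cup e$, one of which is not empty. So the pair is good.

Four manifolds remain:

- $W_1$ and $W_2$, from (0) and (1), with the region between $1^-2^+$ and $2^-3^+$ empty;
- $W_3$ and $W_4$, from (6) and (8), with the hexagon empty.

### 5.2. Reduction to $W_1$ and $W_4$

Reading along $E$ gives presentations of the groups of $W_1,W_2,W_3$. They are
$$\langle x,y,g\mid [x,y],\ \ gxg^{-1}x^{-1}g^2x^{-1}g^{-1}x\,(gy)^r\rangle\tag{5.1}$$
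with $r=1,2,-4$ respectively, where $x,y$ generate the inner peripheral subgroup.

The alternating four-chain is the pretzel link $P(2,2,2,2)$. Its group has meridional generators $x_1,\dots,x_4$ and relators $[x_i,l_i]$, any one of which is redundant. Here $l_i=x_{i-1}x_i^{-1}x_{i+1}$, and the slope $r$ is $l_ix_i^{r+1}$.

Filling cusp $2$ along $1$ and cusp $4$ along $r$ gives $N_3(r)$. Substitute $x_3=x_2x_1^{-1}x_2^{-2}$ and $x_4=l_1x_2^{-1}x_1$ in $l_4x_4^{r+1}$. With $x=x_1$, $y=x_1l_1$ and $g=x_2^{-1}$, this gives (5.1). Since these $N_3(r)$ are hyperbolic, geometrization and Mostow rigidity give
$$W_1\cong N_3(1),\qquad W_2\cong N_3(2),\qquad W_3\cong N_3(-4).$$

Suppose that $M=N_3(r,r')$. By Theorems 2.2 and 2.3, neither $r$ nor $r'$ is $-3,-2,-1,0$ or $\infty$. If neither is $1$, all exceptional slopes of $M$ lie in $\{-3,\dots,2,\infty\}$, so they have distance at most $5$. Thus $M$ is a filling of $N_3(1)\cong W_1$, whose two cusps are exchanged by a symmetry.

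### 5.3. The geometry of $W_1$ and $W_4$

As in [GHMTY], cone both sides of the core of the $2$-handle to the outer cusp. This expresses $W$ as an ideal bipyramid over a $k$-gon. All equatorial edges are identified, and the other edge classes correspond to the components of $\Sigma-(D\cup E)$.

Put the poles at $\infty$ and $0$ and the equatorial vertices at $\zeta_i$. Choose horoballs so that vertex $i$ has determinants $n_i$ and $n_i\zeta_i$ with the poles, and $\pm1$ with its neighbours. Let $\xi=(-1+\sqrt{-7})/2$. Let $\eta\approx-0.9491+0.5958i$ be a root of $2\eta^3+3\eta^2+\eta-1$, and put $\theta=1+\eta-1/\eta\approx0.8067+1.0703i$.

| | $W_1$ | $W_4$ |
|---|---|---|
| edges to $\infty$ | $A,A,C,B,B,C$ | $A,B,A,T,C,T',T$ |
| edges to $0$ | $A,C',B,B,C',A$ | $T',T,C,T',A,B,A$ |
| $n_i$ | $-1,\,1,\,\xi+1,\,1,\,1,\,-\xi-1$ | $1,\,\theta,\,1,\,\eta,\,\theta,\,\eta,\,\eta$ |
| $\zeta_i$ | $1,\,\xi+1,\,\frac\xi2,\,-1,\,-\xi-1,\,-\frac\xi2$ | $\eta,\,\frac\eta\theta,\,\theta,\,1,\,\frac1\theta,\,\frac\theta\eta,\,\frac1\eta$ |

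The $\zeta_i$ wind once monotonically around $0$, so the bipyramid consists of $k$ coherently oriented tetrahedra. The polygon $(\zeta_i)$ has straight angles at vertices $3,6$ for $W_1$, and at vertices $2,5$ for $W_4$. Its angles at the two vertices labelled $A$ sum to $\pi$, and the polygon at the other pole is congruent to it. It follows that every edge has total angle $2\pi$. Identified edges have equal $\lambda$-length, so this is the complete structure.

Every edge of the tetrahedra has $1\le\lambda<\sqrt3$. This implies that the horoballs have disjoint interiors. Otherwise take a pair of least $\lambda$-length and put one of them at $\infty$. By (3.1), the other lies at distance at least $1/\lambda(\infty,u)$ from each vertex $u$ of the cusp triangle containing it. It sees some side $uv$ at an angle of at least $2\pi/3$, which gives $\lambda(u,v)^2\ge3$.

Set $n_{i+k}=-n_i$. The corners of the equatorial polygon are the vectors $(n_{i-1}+n_{i+1})/n_i$, and the sides of the cross-section at a pole are $1/(n_in_{i+1})$. These give the following cusp lattices, where $z=\theta+\eta\approx-0.1424+1.6662i$.

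| | inner lattice | outer lattice |
|---|---|---|
| $W_1$ | $\xi(\mathbb Z+\sqrt{-7}\,\mathbb Z)$ | $\mathbb Z+\sqrt{-7}\,\mathbb Z$ |
| $W_4$ | $(\theta-\eta)(\mathbb Z+z\mathbb Z)$ | $(2/\theta)(\mathbb Z+z\mathbb Z)$ |

Here $|\theta-\eta|\approx1.8188$ and $|2/\theta|\approx1.4922$. Write $M=W(\gamma)$.

**Lemma 5.2.** *If $W=W_4$ then $|\gamma|\le6$. If $W=W_1$ then $|\gamma|<7$.*

*Proof.* The inner slopes of $W_4$ of length at most $6$ correspond to $1$ and $z+n$ with $|n|\le2$. They have distance at most $4$, so Theorem 2.1 gives the first claim.

For $W_1$, all determinants lie in $\mathbb Z[\xi]$ up to a factor of modulus one. So every $\lambda$-length is $1$ or at least $\sqrt2$. Seen from the inner cusp, the horoballs with $\lambda=1$ are centred on $\mathbb Z[\xi]$, and the inner ones among them on $\xi\mathbb Z[\xi]$. Hence every $(1,1,1)$ triangle has an outer corner.

Suppose that $|\gamma|\ge7$ and $|\alpha|\ge4\sqrt2$. Apply (3.2) to $W_1(\alpha,\gamma)$ with $\kappa=2\sqrt2/\pi$. An edge with $\lambda\ge\sqrt2$ contributes at most $0$. A side with $\lambda=1$ has $\psi\ge\pi/4$, and so contributes at most $0$, unless it lies in a $(1,1,1)$ triangle. Such a triangle contributes $3-2\sqrt2<0.18$ in total, and it has an outer corner of length $1$.

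So if $m$ punctures have slope $\alpha$ and $m'$ have slope $\gamma$, then
$$m|\alpha|+0.82\,m'|\gamma|\le4\sqrt2\,(m+m').$$
This forces $m'=0$ and equality throughout. Then some triangle has three inner vertices and $\lambda$-lengths $(1,1,\sqrt2)$, and its corners are parallel to $\alpha$. But its longest corner is $\pm\xi$, which is not parallel to $\alpha$.

Thus $|\gamma|\ge7$ implies $|\alpha|,|\beta|<4\sqrt2$. Such slopes have distance at most $4$. ∎

*Proof of Proposition 5.1.* We triangulate the remaining fillings with at most nine tetrahedra.

Thicken the equatorial polygon to contain the tetrahedra $1234$ and $4561$ for $W_1$, or $1234$ and $4567$ for $W_4$. The four faces spanning straight angles are identified in pairs. The rest of $M$ is a solid torus with meridian $\gamma$. Its boundary is triangulated with $V=2$ vertices for $W_1$ and $V=3$ for $W_4$, and each vertex carries a loop of slope $1$.

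The slope $1$ meets $D$ at most twice, so $\gamma\ne1$ by §5.1. Let $j$ be the length of a shortest edge path of slope $\gamma$. Such a path passes through every vertex.

- For $W_1$ the edges are $\pm1,\pm\xi,\pm(\xi+1)$. By Lemma 5.2, $\gamma$ is $n+\sqrt{-7}$ with $|n|\le6$, or $n+2\sqrt{-7}$ with $|n|\le3$. So $j\le7$.
- For $W_4$, paths with three edges realize $z+n$ for $-2\le n\le1$. By Lemma 5.2, $\gamma$ is $z+n$ with $|n|\le3$, or $2z\pm1$. So $j\le6$.

Cut the solid torus along a meridian $j$-gon. The resulting ball has $2V$ triangular faces, two $j$-gon faces, $V+j$ vertices and $6V+2j$ face corners. So some vertex has at least $V+1$ corners. Triangulate the meridian disc as a fan from that vertex, and cone the ball from it. This uses at most
$$(2V+2j-4)-(j-2+V)=V+j-2\le7$$
tetrahedra. So $M$ needs at most nine, contrary to Theorem 2.2. ∎

## 6. Background for the proof of Theorem 1.2 when the cusp area exceeds $5.24$

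By Proposition 5.1 and Theorem 2.4, the maximal cusp torus of $M$ has area $A>5.24$. Since $\Delta(\alpha,\beta)A\le|\alpha||\beta|\le36$, we have $\Delta(\alpha,\beta)=6$ and $A\le6$.

The only units modulo $6$ are $\pm1$. So we can orient the slopes so that $\beta-\alpha=6\mu$, where $\Delta(\mu,\alpha)=1$. Rotate the cusp plane so that $\mu$ is a real number $w>0$, and arrange that $\alpha$ and $\beta$ have imaginary part $H=A/w$. Put $\omega=w/2$ and $L=\sqrt{9w^2+H^2}$. Then
$$5.607<\sqrt{6A}\le L\le\tfrac12(|\alpha|+|\beta|)\le6,$$
and consequently $H>3$.

We use the following notions and facts from [GMM, §§2–3].

- The orbits of pairs of horoballs are the *classes* $1,2,\dots$, with $\lambda$-lengths $1=e_1\le e_2\le\cdots$.
- A horoball $u$ has class $i$ if the pair $(\infty,u)$ does. Each class consists of two orbits of horoballs under the cusp lattice.
- A *triple* of type $(i,j,k)$ is an orbit of triples of horoballs whose pairs have these classes. There is no triple of type $(i,i,i)$.

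Let
$$h(a,b)=\frac{1+a^2+b^2}{ab},$$
the total corner length of a triangle with $\lambda$-lengths $1,a,b$. It decreases in both variables on $1\le a\le b\le1.36$. Call such a pair $(a,b)$ *admissible* if $2h(a,b)\ge L$. For an admissible pair, define
$$\tau=b/a,\quad \ell=h(a,b)/3,\quad s=1-\ell^2,\quad \omega=\ell\cos\phi,\quad\sigma=\sin^2\phi .$$
Then $\ell>0.9345$, $s<0.127$, and
$$H\le6\ell\sin\phi,\qquad \ell^2\sin2\phi>5.24/6.\tag{6.1}$$

A positive combination of monomials in $a,b$ is a convex function of $(\log a,\log\tau)$, and so is its logarithm. Segments and polygons are taken in these logarithmic coordinates. An upper bound for such a function on a polygon need only be checked at the vertices. We use the following points $(a,\tau)$.

| | | | |
|---|---|---|---|
| $O=(1,1)$ | $Q_1=(1,1.08)$ | $Q_2=(1,1.25)$ | $Q_3=(1,1.36)$ |
| $P_1=(1.116,1)$ | $P_2=(1.103,1.025)$ | $P_3=(1.067,1.11)$ | $P_4=(1.031,1.25)$ |
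| $P_5=(1.022,\frac{1.36}{1.022})$ | $R=(1.036,1.08)$ | | |

We have $2h<5.607$ at each $P_i$, and hence on each segment $P_iP_j$. So an admissible pair has smaller $a$ than any point of these segments with the same $\tau$. In particular it lies in $OP_1P_5Q_3$, so $a<1.116$ and $ab<1.39$.

**Lemma 6.1.** *An admissible pair satisfies:*

1. *$a^2b^{1.03}\le\ell^{-5.5}$ and $a^{3.13}b^{1.03}\le\ell^{-6.76}$;*
2. *$\omega^2$ and $\ell^2\sigma$ are at least $0.2564+0.526s+1.64s^2$;*
3. *$4\sigma\ge\ell^{-7.4}$ and $\omega<1/(ab)$;*
4. *$w>\ell^{-1.81}\ge a$.*

*Proof.* For (1), evaluate at $O,P_1,P_5,Q_3$.

By (6.1), both quantities in (2) exceed $\frac12\big(\ell^2-\sqrt{\ell^4-(5.24/6)^2}\big)$. As a function of $s$ this has positive third derivative, so Taylor's theorem gives (2).

If $4\sigma<t:=\ell^{-7.4}$, then $t<2$, and (6.1) gives $t^{17/37}(4-t)>3.05$. But this function has maximum less than $3.048$.

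If $\cos^2\phi\ge t:=\ell^{8.68}$, then $t>1/2$, and (6.1) gives $t^{1+4/8.68}(1-t)>0.1906$. But this function has maximum less than $0.19$. So $\omega<\ell^{5.34}\le1/(ab)$, by (1). This proves (3).

Finally, $(1-s)^{-1.81}\le1+1.81s+3.1s^2$ for $s<0.127$. So (4) follows from (1) and (2). ∎

## 7. An upper bound for $L$

The boundary polygons of slope $\beta$ climb the narrow cylinder $\mathbb C/w\mathbb Z$. We show that they gain nothing by visiting a horoball more than once per period.

**Proposition 7.1.** *The pair $(e_2,\min(e_3,1.36))$ is admissible.*

*Proof.* Starting from $(1,1)$, increase $a=b$ until $a=e_2$, and then increase $b$ to $\min(e_3,1.36)$. Suppose that the proposition fails. Then the path has a last admissible pair, at which $2h=L$.

For a pair $(a,b)$ on the path, the Euclidean triangle with sides $1,a,b$ is acute. Let $\kappa$ be the sine of the angle opposite the side $1$. The sine rule identifies the maximizing angles in the definition of $\Phi$, and gives
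$$h(a,b)=\pi\kappa+\Phi(1)+\Phi(1/a)+\Phi(1/b).\tag{7.1}$$

Call the horoballs of class $1$ *heavy*, and also those of class $2$ if $a=e_2$. For a heavy ball $u$ of class $i$, put
$$t_u=1/e_i-1/b,\qquad \epsilon_u=\Phi(1/e_i)-\Phi(1/b).$$
The angle opposite the side $1$ has cosine less than $0.691$. Hence $\epsilon_u\le\min(1.382\,t_u,\,0.28)$.

At the last admissible pair, we claim that
$$\epsilon_u<w(1-\cos\phi),\qquad \epsilon_u+\epsilon_v<2g\sin\phi,\tag{7.2}$$
where $u,v$ are distinct heavy balls in the cylinder and $g$ is their difference in height.

Say $t_u\ge t_v$. Some lifts of $u$ and $v$ have horizontal distance at most $\omega$. So (3.1) and Lemma 6.1(1),(3) give
$$g^2>a^{-2}(e_i^{-2}-b^{-2})\ge1.38\,t_u .$$
Also $w(1-\cos\phi)=2\ell\cos\phi(1-\cos\phi)$. Lemma 6.1(2) gives $0.2564\le\sigma\le0.7436$, and gives $\sigma>0.337$ when $b\ge1.18$. So $w(1-\cos\phi)$ always exceeds $0.22$, and exceeds $0.28$ when $b\ge1.18$. Likewise $g\sin\phi>1.382\,t_u$ when $t_u\le0.18$, and $g\sin\phi>0.28$ when $t_u\ge0.18$. This proves (7.2).

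Keep $\phi$ fixed and move slightly further along the path. Then (7.2) still holds, and $2h<L$.

Take the surface of Lemma 3.1 for $\beta$. Orient the polygons of slope $\beta$ upwards, and let $K\beta$ be their sum. There are at most $2K$ triangles. By (3.2), the total length of all boundary polygons is at most
$$2K\big(\pi\kappa+3\Phi(1/b)\big)+\sum\epsilon_v,\tag{7.3}$$
where the sum runs over all visits of the polygons to heavy balls.

Define the *loss* of a path to be its length minus the component of its displacement in the direction $e^{i\phi}$. Order the heavy balls in the cylinder by height. Let $F$ be a function on them which increases by $\epsilon_v$ on stepping up to $v$. If a polygon of slope $\beta$ visits the heavy ball $u$, and next the heavy ball $v$, we claim that
$$\epsilon_v\le F(v)-F(u)+\text{loss}.\tag{7.4}$$

- If $v$ is above $u$, this is clear.
- If $v$ is below $u$ by height $g$, the loss is at least $2g\sin\phi$. Apply the second part of (7.2) to each consecutive pair of heavy balls between them.
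- If $v-u$ is a non-zero multiple of $w$, apply the first part of (7.2).
- If the subpath is closed, its loss is its length. By the triangle inequality in Lemma 3.1, its first corner has length at least $1/(a(a+1))>0.4$.

On any other boundary polygon, the length between successive heavy visits exceeds $0.4$, and so exceeds $\epsilon_v$.

Sum (7.4), and use (7.1) and (7.3). This gives $\langle\beta,e^{i\phi}\rangle\le2h$. In the same way $\langle\alpha,e^{i(\pi-\phi)}\rangle\le2h$. Adding,
$$2L=6w\cos\phi+2H\sin\phi\le4h,$$
a contradiction. ∎

From now on $a=e_2$ and $b=\min(e_3,1.36)$. Two class $1$ horoballs differing by $w$ have $\lambda$-length $w$, and $w>a$ by Lemma 6.1(4). Hence $w\ge b$.

## 8. Horoballs in the cylinder

From now on a *ball* is a horoball of class $1$, $2$ or $3$, where class $3$ is omitted if $e_3>1.36$. Balls of class $1$ or $2$ are *large*.

An *arc* is a segment joining two balls, and its class is the class of that pair. It is *tight* if the pair has $\lambda$-length less than $b$. By (3.1):

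$(*)$ Arcs of class $k$ joining balls of classes $i$ and $j$ have length $e_k/(e_ie_j)$, and they are all equal as vectors up to sign.

### 8.1. Triples

Let $\mathcal T$ be the set of triples that involve only classes of balls. Each has three corners, which are arcs. An *ear* is a triple of type $(i,i,j)$.

**Lemma 8.1.** *At most one member of $\mathcal T$ involves only a given pair of classes. If $\mathcal T$ contains an ear and $|\mathcal T|>2$, then for some ordering $i,j,k$ of $1,2,3$ it is one of the following:*

- (C) $\{(i,i,j),(k,k,j),(i,j,k)\}$;
- (D) $\{(i,i,j),(j,j,k),(k,k,i)\}$;
- (G) $\{(i,i,j),(i,j,k),(i,j,k)\}$.

*In case* (G) *there is $g\in\Gamma$ such that $g^{\pm1}\infty$, $g^{\pm2}\infty$, $g^{\pm3}\infty$ represent the balls of classes $i,j,k$. The corners are the arcs joining $g^m\infty$ to $g^n\infty$ with $|m-n|\le3$.*

*Proof.* As in [GMM], we turn triples into handles. First we show that the ideal triangles in question have disjoint interiors.

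Two crossing edges would have $\lambda\lambda'\ge2>1.36^2$, by Ptolemy's relation. Suppose that an edge of $\lambda$-length $\lambda$ pierces a triangle. A side of $\lambda$-length $\lambda'$ subtends an angle $\vartheta$ about this edge, and $\lambda\lambda'\ge2\sin(\vartheta/2)$. At most two sides have class $3$. So the three angles sum to at most
$$4\arcsin(1.36^2/2)+2\arcsin(1.39/2)<2\pi,$$
which is impossible.

Thus the edges and triangles give $1$-handles and $2$-handles attached to a collar of $\partial M$. A triple in which some class appears once cancels the $1$-handle of that class. Suppose that such cancellations leave one $1$-handle and one $2$-handle, attached along an essential curve of length at most $7$. Then $M$ contains a necklace manifold with non-elementary image. It follows that $M$ is a filling of it [GHMTY, §1], contrary to Proposition 5.1.

Two triples on two classes give length $4$ or $5$. Three triples which include an ear give length at most $7$, except in (C) and (D). The attaching curve is essential unless the corresponding closed chain of horoballs cancels completely by backtracking. This requires even length, so there are three possibilities.

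- Two ears $(i,i,j)$. Cancellation makes them the same triple.
- Types $(i,i,j),(i,i,k),(j,j,k)$. Cancellation makes the three ears attached to the triangle $(j,j,k)$ share their apex. Then $(*)$ gives $e_k=2e_j$, which is false.
- Types $(i,i,j),(i,j,k),(i,j,k)$. Cancellation gives a chain $v_0v_1v_2v_3$ of class $i$ edges in which $v_0v_1v_2$ and $v_1v_2v_3$ represent the same ear. As $\Gamma$ is torsion-free, $v_n=g^nv_0$ for some $g$. This is (G).

In (G), the six corners of the two $(1,2,3)$ triples bound a disc which is triangulated by the corners of the ear. So (G) cannot hold for two different ears. Any other enlargement of (C), (D) or (G) contains a set already excluded. ∎

### 8.2. Differences in height

Consider two distinct balls in the cylinder, of classes $i$ and $j$, with difference in height $g$. *Their two arcs* are the vectors $z$ and $z-w$ between them with $0\le\operatorname{Re}z<w$. Let $\lambda\le\lambda'$ be the $\lambda$-lengths of these arcs, each replaced by $b$ if it exceeds $b$. Define
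$$m^2=\frac{\lambda^{1+c}\,\lambda'^{\,1-c}}{e_i^2e_j^2},$$
where $c=0.08$ if both balls are large and $c=0.03$ otherwise.

**Lemma 8.2.** *We have $g^2+\omega^2\ge m^2$. The two arcs have different classes if one of the balls is large, or if both arcs are tight.*

*Proof.* Put $d=\lambda/(e_ie_j)$, $d'=\lambda'/(e_ie_j)$ and $\rho=d'/d$. Then $g$ is at least the height of a triangle with base $w$ and sides $d,d'$, if there is one. In any case
$$g^2+\omega^2\ge dd'\Big(1-\frac{(\rho-1)^2}{\rho}\Big(\frac{(d+d')^2}{4w^2}-\frac12\Big)\Big).$$
We have $1\le\rho\le b\le w$. Also $d'\le b$, and $d'\le1$ if a ball has class $3$. So $(d+d')/w$ is at most $1+1/\rho$ in general, and at most $(1+1/\rho)/\rho$ in the latter case. For $\rho\le1.36$, the factor multiplying $dd'$ is therefore at least $\rho^{-0.08}$, respectively $\rho^{-0.03}$.

If the arcs have the same class, then $z=\omega$ by $(*)$. When one ball is large, this contradicts $\omega<1/(ab)$. Two tight arcs of the same class between class $3$ balls contradict Lemma 8.1. ∎

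**Lemma 8.3.** *Let $u,v,u'$ be distinct balls in the cylinder, with the height of $v$ weakly between the other two. Assume that each of the pairs $uv$, $vu'$ has at most one tight arc. Then no arc of class at most $3$ joins $u$ to $u'$ in the following situations.*

- (a) *$u,v$ are large, $u'$ has class $3$, and $uv$ has no tight arc if $u,v$ both have class $2$.*
- (b) *$u,u'$ are large, the arc has class at most $2$, and $uv,vu'$ have at most one tight arc in total if $v$ has class $3$.*
- (c) *All three balls are large, and $u,u'$ have different classes.*

*Proof.* Let $m_1,m_2$ belong to the two pairs. The three balls do not all have the same class, since $H>3$. The table gives an upper bound $x$ for the length of the arc and a lower bound for $m_1^2m_2^2$.

| classes of $u,v,u'$ | $x$ | $m_1^2m_2^2\ge$ |
|---|---|---|
| $1$, large, $3$; or $1,3,2$ | $1$ | $a^{-3.08}b^{-1.03}$ |
| $2$, large, $3$; or $2$, any, $2$ | $1/a$ | $a^{-4}b^{-1.03}$ |
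| $1$, any, $1$ | $a$ | $a^{-1.13}b^{-1.03}$ |
| $1$, large, $2$ | $\tau$ | $\tau^{1.84}a^{-4.16}$ |

Put $y=\max(x^{0.8},x^{0.5})$. In every row, Lemma 6.1(1) gives
$$m_1m_2\ge y\,\ell^{3.38},\qquad m_1^2,\,m_2^2\ge\max(y,1)\,\ell^{5.5}.\tag{8.1}$$
We show that (8.1), with $1/a\le x\le1.36$, forces the heights of $u$ and $u'$ to differ by more than $x$.

Decrease $m_1,m_2$ until the first inequality is an equality, keeping the second. Then
$$|m_1^2-m_2^2|\le x(\ell^{1.26}-\ell^{5.5})\le2.12\,sx .$$
Also $4y\ell^{3.38}-x^2\ge4\ell^{3.38}-1$. For $x\ge1$ this follows from $\ell^{3.38}>0.79$, and for $x\le1$ from $\ell^{3.38}\le x$.

Put $p_i=m_i^2-\omega^2$. Using $\omega^2=\ell^2-\ell^2\sigma$ and Lemma 6.1(2),
$$\begin{aligned}2(p_1+p_2)-x^2-\frac{(p_1-p_2)^2}{x^2}&\ge4\ell^{3.38}-4\omega^2-1-4.5s^2\\&\ge0.0256-0.656s+4.39s^2>0 .\end{aligned}$$
By Heron's formula, $\sqrt{p_1}+\sqrt{p_2}>x$. Now apply Lemma 8.2. ∎

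### 8.3. The possible patterns

Assume here that $e_3\le1.36$. Order the balls in the cylinder by height. A *gap* is a consecutive pair of balls, together with its two arcs. There are six gaps in a period. Large balls have distinct heights, since $\omega<1/a^2$.

**Proposition 8.4.** *We have $|\mathcal T|\le3$, and one of the following holds.*

**Case I.** *There is an ear $(i,i,j)$ with $\{i,j\}=\{1,2\}$. The cyclic order of the classes is $j,i,i,j,3,3$. There is at most one other triple in $\mathcal T$, and it has type $(j,j,3)$ or $(j,3,3)$.*

**Case II.** *No tight arc joins two large balls, and the tight arcs in the six gaps satisfy the following.*

1. *There are at most four of them, and at most three if the class $3$ balls are consecutive.*
2. *If a $(3,3)$ gap contains two, there are no others. If it contains one, no gap contains two.*
3. *At most two have class $1$, with one exception: there may be two in $(1,3)$ gaps and one in a $(2,3)$ gap, provided that $b>\ell^{-1.81}$.*

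*Proof.* In (G), each pair of balls is joined by at most one corner. If $k=3$, three large balls are pairwise joined by corners, contrary to Lemma 8.3(b),(c). If $k\ne3$, a class $3$ ball is joined to three large balls. Two of these lie on the same side of it in height, contrary to Lemma 8.3(a). The same argument, with Lemma 8.2, excludes a set $\mathcal T$ consisting of three or more triples of type $(1,2,3)$. So $|\mathcal T|\le2$, or $\mathcal T$ is (C) or (D).

Suppose that there is an ear $(i,i,j)$ with $\{i,j\}=\{1,2\}$. At most one triple has exactly one edge of class $3$. So each class $3$ ball has at most one tight arc to a large ball. By Lemma 8.3(b), all three corners of the ear lie in gaps. Since $w>a$, they form a path $j,i,i,j$. By Lemma 8.3(a), no corner joins class $i$ to class $3$.This leaves only the types $(j,j,3)$ and $(j,3,3)$, and by Lemma 8.1 at most one such triple occurs. This is Case I.

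Suppose now that there is no such ear. A triple $(i,j,3)$ with $i,j\le2$ has at most two tight corners, and a triple $(j,3,3)$ has at most one. We use the following observation.

$(**)$ Suppose that both $(i,3)$ corners of an ear $(i,i,3)$ lie in gaps. Then neither gap contains a second tight arc.

Indeed, the two gaps are congruent by $(*)$. A second tight arc in one would give a second tight arc in the other, and hence two triples of type $(1,2,3)$.

Assertion (2) is immediate. Assertion (1) needs proof only for $\mathcal T=\{(1,1,3),(2,2,3),(1,2,3)\}$.

If five tight arcs lie in gaps, then three of them join some class $i$ to class $3$. By $(**)$ they lie in three gaps, forming a path $i,3,i,3$. The ear on the other large class has a corner at the middle class $3$ ball. That corner passes the height of a class $i$ ball, contrary to Lemma 8.3(a).

If the class $3$ balls are consecutive and four tight arcs lie in gaps, then both adjoining gaps contain corners of ears. By $(*)$, the two ear corners at each class $3$ ball are the same vectors $\pm z_0$. So the upward corner from the lower ball ends no higher than the upward corner from the upper ball. They therefore end at the same large ball, and the two class $3$ balls coincide. This proves (1).

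Three tight arcs of class $1$ in gaps can only be the two $(1,3)$ corners of an ear $(1,1,3)$ and the $(2,3)$ corner of a triple $(1,2,3)$. Suppose that this happens and that $b\le\ell^{-1.81}$. Then $w>b$, so the third corner of the ear joins the two class $1$ balls.

If $a<b$, take the class $1$ ball carrying the $(1,3)$ corner of the $(1,2,3)$ triple. If $a=b$, take the other class $1$ ball. By $(**)$, the three corners at this ball lead to three different balls. So one of them passes the height of another ball.

- If it is the $(1,1)$ corner, its length is $b$ and $m_1^2,m_2^2\ge b^{-1.03}$.
- Otherwise its length is at most $1$ and $m_1^2,m_2^2\ge b^{-3.03}$. The product $m_1^2m_2^2$ is at least $b^{-3.03}$ if $a<b$, and at least $a^{-4.06}$ if $a=b$.

In both cases (8.1) holds, with $x=b$ or $x=1$ respectively. This contradiction proves (3). ∎

## 9. Completion of the proof of Theorem 1.2

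We show that $H>6\ell\sin\phi$, contradicting (6.1).

### 9.1. The cases in which the large balls suffice

Suppose that $e_3>1.36$, or that Case II holds with $\tau\ge1.25$. Consider the four consecutive pairs of large balls. Each has $m^2\ge2\omega^2$, by Lemma 6.1(3). In this range $\sqrt{m^2-\omega^2}$ is convex in $\log m$. So if $\bar m$ is the geometric mean of the four values, then
$$36\ell^2\ge9w^2+16(\bar m^2-\omega^2)\ge5b^2+16\bar m^2 .$$

In Case II we have $\bar m=\tau$. The right side is then at least $21\tau^2>32.8$, while $36\ell^2\le32.49$.

If $e_3>1.36$, then $b=1.36$ and $a<1.022$. By Lemma 8.1, at most three of the eight arcs are tight, and at most two have class $1$. So $\bar m^2\ge b^{1.19}a^{-1.73}$, and the right side is at least $32.31-40\log a$. The left side is convex in $\log a$. It is less than $32.05$ at $a=1$ and less than $31.40$ at $a=1.022$. Again we have a contradiction.

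### 9.2. Estimates for one gap

From now on $e_3\le1.36$. For a gap of height $g$, put
$$v=\frac{m^2}{\ell^2},\qquad \delta=2\sigma\Big(1-\frac g{\ell\sin\phi}\Big).$$
By (6.1), the six values of $\delta$ have non-negative sum.

**Lemma 9.1.**

1. *If $4\sigma v\ge1$, then $\delta\le1/v-1$. This applies whenever $m^2\ge\ell^{9.4}$.*
2. *If $v\le1$, then $\delta\le\min(-2\log v,\ 0.15-1.28\log v)$.*
3. *If $v\ge1$, then $\delta\le-\sin2\phi\,\log v$.*

*Proof.* Put $G=g/(\ell\sin\phi)$. Lemma 8.2 says that $G^2\ge1-(1-v)/\sigma$. Hence
$$G^2-\Big(1-\frac{1-v}{2\sigma v}\Big)^2\ge\frac{(1-v)^2(4\sigma v-1)}{4\sigma^2v^2}.$$
With Lemma 6.1(3), this gives (1).

For (2), the inequality $G\ge\min(1,G^2)$ gives $\delta\le2(1-v)$. Bound this concave function of $\log v$ by its tangents at $v=1$ and $v=0.64$.

For (3), note that $2\sigma\sqrt{1+(v-1)/\sigma}$ has derivative at least $\sin2\phi$ with respect to $\log v$. ∎

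Call a gap *narrow* if $m^2<\ell^{9.4}$. Fix a cyclic order and a pattern of tight arcs. Then $1/v$ and $-\log v$ are convex in $(\log a,\log\tau)$, so sums of the bounds in Lemma 9.1 can be checked at vertices.

The following rules suffice to evaluate them. A gap with no tight arc has $m^{-2}=e_i^2e_j^2/b^2$. With no tight arcs at all,
$$\sum m^{-2}\le\frac{1+2a^2}{b^2}+2a^2+b^2 .$$
If the class $3$ balls are not consecutive, the bound improves to $(1+a^2)/b^2+1+3a^2$. A tight arc of class $1$ multiplies $m^{-2}$ by $b^{1+c}$, and one of class $2$ multiplies it by $\tau^{1+c}$. Two tight arcs in the same gap multiply it by $b\tau a^{c}$.

### 9.3. The case that $\tau\le1.25$ and no gap is narrow

The pair $(a,\tau)$ lies in $OP_1P_4Q_2$. We have $b\le\ell^{-1.81}$ on $OP_1P_2$. So the exceptional pattern in Proposition 8.4(3) can occur only in $OP_2P_4Q_2$.

Maximizing over the patterns allowed by Proposition 8.4 gives the following bounds. At $P_1$ the exceptional pattern is omitted, and at $P_2$ only that pattern is needed.

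| vertex | $O$ | $P_1$ | $P_2$ | $P_4$ | $Q_2$ |
|---|---|---|---|---|---|
| $\sum m^{-2}\le$ | $6$ | $6.846$ | $6.867$ | $6.79$ | $6.53$ |
| $6/\ell^2\ge$ | $6$ | $6.873$ | $6.875$ | $6.87$ | $6.64$ |

By Lemma 9.1(1) and convexity, $\sum\delta<0$ unless $a=b=1$.

If $a=b=1$, every gap has $\delta\le0$, so every gap has $\delta=0$. Then all twelve arcs have length $1$. If $e_4>1$, this gives $|\mathcal T|\ge4$, contrary to Proposition 8.4. If $e_4=1$, the cusp torus contains eight disjoint discs of diameter $1$. Then $A\ge4\sqrt3>6$, which is also impossible.

### 9.4. The case that $\tau\le1.25$ and some gap is narrow

On $OP_1P_4Q_2$ we have $a^{1.03}b^2\le\ell^{-9.4}$. So the narrow gap is a $(3,3)$ gap containing a tight arc.

On the convex hull of $O,P_1,P_3,R$ we have $a^{3.03}\tau^4\le\ell^{-9.4}$, so no gap is narrow there. Hence $(a,\tau)\ne O$, and it lies in $ORQ_1$ or in the convex hull of $Q_1,R,P_3,P_4,Q_2$.

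Use Lemma 9.1(1) for the five other gaps, and Lemma 9.1(2) for the narrow one. The resulting upper bounds for $\sum\delta$ are as follows.

| bound for the narrow gap | $O$ | $Q_1$ | $R$ | $P_3$ | $P_4$ | $Q_2$ |
|---|---|---|---|---|---|---|
| $-2\log v$ | $0$ | $-0.04$ | $-0.01$ | | | |
| $0.15-1.28\log v$ | | $-0.02$ | $-0.04$ | $-0.03$ | $-0.02$ | $-0.10$ |

By convexity $\sum\delta<0$, a contradiction.

### 9.5. The case that $\tau\ge1.25$

By §9.1, Case I holds. The pair $(a,\tau)$ lies in $Q_2P_4P_5Q_3$. There $\ell\le0.95$, so $\sin2\phi>0.96$.

The three gaps between large balls have $v\ge1$. By Lemma 9.1(3), they contribute at most $X=-0.96\log(v_1v_2v_3)$. Let $v_0$ and $v_*$ be the values for a $(j,3)$ pair with no tight arc and with one tight arc of class $j$. Neither is narrow, by Lemma 6.1(1). Let $v$ belong to the $(3,3)$ gap. There are three possibilities.

If there is a triple $(j,3,3)$, the $(j,3)$ gaps have no tight arcs. So
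$$\textstyle\sum\delta\le X+2(1/v_0-1)+0.15-1.28\log v .$$

If there is no such triple and $4\sigma v\ge1$, then
$$\textstyle\sum\delta\le X+2(1/v_*-1)+(1/v-1).$$

If there is no such triple and $4\sigma v<1$, discard one class $3$ ball. The other has at most one tight arc to a large ball. Counting the missing sixth gap as having height $0$, so that its $\delta$ is $2\sigma$, we get
$$\textstyle\sum\delta\le X+(1/v_*-1)+(1/v_0-1)+1/(2v).$$

The three right sides are convex. At $Q_2,P_4,P_5,Q_3$, and for both values of $j$, they are less than $-0.15$, $-0.05$ and $-0.13$ respectively. So $\sum\delta<0$.

Thus Assumptions 2.5 are contradictory in every case, and Theorem 1.2 is proved. ∎

## References

[Ag1] I. Agol, *Bounds on exceptional Dehn filling*, Geom. Topol. 4 (2000), 431–449.

[Ag2] I. Agol, *Bounds on exceptional Dehn filling II*, Geom. Topol. 14 (2010), 1921–1940.

[BGZ1] S. Boyer, C. McA. Gordon and X. Zhang, *Characteristic submanifold theory and toroidal Dehn filling*, Adv. Math. 230 (2012), 1673–1737.

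[BGZ2] S. Boyer, C. McA. Gordon and X. Zhang, *Dehn fillings of knot manifolds containing essential once-punctured tori*, Trans. Amer. Math. Soc. 366 (2014), 341–393.

[BGZ3] S. Boyer, C. McA. Gordon and X. Zhang, *Dehn fillings of knot manifolds containing essential twice-punctured tori*, arXiv:2004.04219.

[Cr] T. Crawford, *A stronger Gordon conjecture and an analysis of free bicuspid manifolds with small cusps*, Ph.D. thesis, Boston College, 2018.

[Du] N. Dunfield, *A census of exceptional Dehn fillings*, arXiv:1812.11940.

[GHMTY] D. Gabai, R. Haraway, R. Meyerhoff, N. Thurston and A. Yarmola, *Hyperbolic 3-manifolds of low cusp volume*, Duke Math. J.; arXiv:2109.14570.

[GMM] D. Gabai, R. Meyerhoff and P. Milley, *Minimum volume cusped hyperbolic three-manifolds*, J. Amer. Math. Soc. 22 (2009), 1157–1215.

[Go1] C. McA. Gordon, *Boundary slopes of punctured tori in 3-manifolds*, Trans. Amer. Math. Soc. 350 (1998), 1713–1790.

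[Go2] C. McA. Gordon, *Dehn filling: a survey*, Banach Center Publ. 42 (1998), 129–144.

[La] M. Lackenby, *Word hyperbolic Dehn surgery*, Invent. Math. 140 (2000), 243–282.

[LM] M. Lackenby and R. Meyerhoff, *The maximal number of exceptional Dehn surgeries*, Invent. Math. 191 (2013), 341–382.

[Ma] B. Martelli, *Dehn surgery on the minimally twisted seven-chain link*, arXiv:1808.08430.

[MP] B. Martelli and C. Petronio, *Dehn filling of the "magic" 3-manifold*, Comm. Anal. Geom. 14 (2006), 969–1026.

[Mat] S. Matveev, *Algorithmic topology and classification of 3-manifolds*, second edition, Springer, 2007.

[Pe] R. Penner, *The decorated Teichmüller space of punctured surfaces*, Comm. Math. Phys. 113 (1987), 299–339.

[Ro] F. Roukema, *Exceptional slopes on manifolds of small complexity*, arXiv:1210.1824.
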